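# The Torus Canard Explosion and its Breakdown near Folded Limit Cycle Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Torus canards follow an attracting and then a repelling family of limit cycles through a fold. Computations suggest that they form an *explosion of invariant tori*, analogous to the canard explosion of periodic orbits in the plane. We prove this for real-analytic systems with two fast variables and one slow variable, without assuming that the rotation is slow or that the system is rotationally symmetric. We then show that, in contrast to the planar case, the explosion can end at an intermediate size. This size is determined by a complex limit cycle whose Floquet exponent is in resonance with the rotation. Under a geometric condition on the resonance we find the exact exponent of the exponentially small splitting of the slow manifolds. Beyond the critical size the canard tori do not exist, and there are horseshoes and strange attractors with SRB measures. For the periodically forced van der Pol equation we obtain the threshold in closed form, for every forcing frequency and every non-zero amplitude.

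**Keywords:** torus canards, geometric singular perturbation theory, invariant tori, exponentially small splitting, strange attractors

**MSC2020:** 34E17, 34E15, 34C45, 37D45

## 1 Introduction

In a planar fast-slow system, the passage of an equilibrium through a fold of the critical manifold produces a *canard explosion*: a family of periodic orbits grows to $O(1)$ size within an exponentially small parameter interval [4, 7, 20]. Geometric singular perturbation theory describes this in detail.

Much less is known when the layer problem has a manifold of limit cycles. Guckenheimer [11] proposed a global theory for such *oscillatory* systems. Jelbart, Kuehn and Kuntz [17] took a step in this direction by analysing a regular fold of cycles with the blow-up method, which requires the rotation to be slower than the radial motion. Regular folds of fast-slow maps are treated in [16].

The oscillatory counterpart of the canard explosion arises when the averaged slow drift vanishes at the fold. The resulting *torus canards* were found in a Purkinje cell model [19], and they mediate the transition from spiking to bursting in many neuron models [3, 5]. With rotational symmetry the problem is planar, and there is an explosion of invariant tori [15]. Without symmetry, the closest results we know of are the following.

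- Vo [25] related torus canards to canards of an averaged system.
- Burke et al. [6] and Wang, Vo and Kaper [26] located maximal torus canards in weakly forced systems by Melnikov theory, at frequencies $\omega=O(\sqrt\varepsilon)$. In [6] the formula, which contains a factor $\exp(-\omega^2/2\varepsilon)$, is also stated for $\omega=O(1)$.
- Canard solutions of difference equations and maps were constructed in [8, 9, 10].
- Breakdown of canard tori and of invariant circles was observed numerically in [18, 24].
- Horseshoes and strange attractors are known for slowly forced relaxation oscillators [12, 13], where the angle is a slow variable.

These results do not decide whether the canard tori exist. A torus of $O(1)$ size amplifies perturbations by a factor $e^{c/\varepsilon}$, so the answer depends on terms that no finite order of averaging detects.

The purpose of this article is to answer this question. Theorem 3.1 establishes the explosion of normally hyperbolic tori for general analytic systems. Theorem 3.2 identifies where it ends. Let $\lambda$ be the Floquet exponent of the cycles, regard the slow time $\tau$ as a function of $\lambda$, and continue it to the imaginary axis. The relevant number is
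$$\kappa=\int_0^\omega \operatorname{Im}\tau\big|_{\lambda=i\nu}\,d\nu .$$
A canard that accumulates the expansion $e^{I/\varepsilon}$ along the repelling cycles is realised by an invariant torus if $I<\kappa$. If $I>\kappa$, there is no such torus, and there are horseshoes and strange attractors instead. For the forced van der Pol equation,
$$\kappa=\frac{\omega^2}{4}+\frac23\Big(1-\operatorname{Re}(1+i\omega)^{3/2}\Big)=\frac{\omega^2}{2}-\frac{\omega^4}{64}+O(\omega^6).\tag{1.1}$$

Several ideas in the proofs come from other settings. We magnify a neighbourhood of the limit cycle manifold as is done for planar canards in [4]. The threshold is a relative of Neishtadt's buffer points for delayed Hopf bifurcations [22]. Continuing invariant manifolds to a complex singularity and comparing them through an inner equation is standard for separatrix splitting; see [2] and its references. The return map we arrive at is of the type studied by Afraimovich and Shilnikov [1]. Its rescaling to a Hénon-like family follows the pattern of [23], and the SRB measures come from the theory of Wang and Young [27, 28].

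Section 2 contains the assumptions and the singular geometry. The results are stated in Section 3 and proved in Section 4. Section 5 treats forced planar systems and the van der Pol equation, and Section 6 lists what remains open.

## 2 Assumptions and Setting

We consider real-analytic systems
$$x'=f(x,y,\theta)+\varepsilon f_1(x,y,\theta,a,\varepsilon),\qquad \theta'=\omega,\qquad y'=\varepsilon g(x,y,\theta,a,\varepsilon),\tag{2.1}$$
where $x,y\in\mathbb R$, $\theta\in\mathbb R/2\pi\mathbb Z$, the frequency $\omega>0$ is fixed, $0<\varepsilon\ll1$, and $a$ is a parameter near $0$. A system with two fast variables and one slow variable takes this form near a limit cycle after division by the angular velocity, provided that $a$ does not enter its layer problem. We write $\langle\cdot\rangle$ for the mean over $\theta$.

**Assumption 1** (Folded limit cycle manifold). For $\varepsilon=0$ there is an analytic family of cycles $x=X(u,\theta)$, $y=Y(u)$, with $u$ in an open interval $J\ni0$ and Floquet exponents $\lambda(u)=\langle f_x(X,Y,\theta)\rangle$. We have $Y(0)=0$ and $X_u(0,\theta)>0$, and $Y_u/u$ and $\lambda/u$ are positive analytic functions on $J$.

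**Assumption 2** (Canard condition). Let $G(u)=\langle g(X,Y,\theta,0,0)\rangle$. Then $G/u$ is a positive analytic function on $J$, and $\langle g_a(X,Y,\theta,0,0)\rangle>0$ at $u=0$.

The averaged reduced problem $dY/d\tau=G$ therefore passes through the fold from the attracting cycles $u<0$ to the repelling cycles $u>0$. Its solution is
$$\tau=T(u):=\int_0^u \frac{Y_u}{G}\,du .$$
We write $\lambda(\tau)$ for $\lambda(T^{-1}(\tau))$, and we set $\dot\lambda=d\lambda/d\tau$ and $I(\tau)=\int_0^\tau\lambda\,d\tau$.

**Proposition 2.1.** *Let $\chi=1+\lambda(u)^2/\omega^2$. There are analytic functions $V_0,\phi$ and a transversal vector field $n=(n_1,n_2)$, all depending on $(u,\theta)$, such that the substitution*
$$(x,y)=(X,Y)+\varepsilon\,(V_0+W/\chi)\,n,\qquad \tau=T(u)+\varepsilon\phi(u,\theta),\qquad a=\varepsilon\alpha\tag{2.2}$$
*transforms (2.1), for bounded $W$ and $\alpha$, into*
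$$\tau'=\varepsilon(1+P),\qquad\theta'=\omega,\qquad W'=\lambda(\tau)W+Q .\tag{2.3}$$
*The functions $P,Q$ are analytic in $(\tau,\theta,W,\alpha,\varepsilon)$, and*
$$P=P_0(\tau,\theta)W+O(\varepsilon),\qquad Q=\varepsilon\big(Q_0(\tau,\theta,W)+\alpha Q_1(\tau,\theta)\big)+O(\varepsilon^2),\qquad\langle Q_1\rangle(0)>0 .$$

*Proof.* Let $n_2$ be a real polynomial in $u$, with coefficients analytic in $\theta$, which equals $1/X_u$ at $u=0$. (One more interpolation condition is imposed in Section 4.3.) Put $n_1=(X_un_2-1)/Y_u$, so that $X_un_2-Y_un_1=1$. Setting $(x,y)=(X,Y)+vn$ and $v=\varepsilon V$ gives
$$u'=\varepsilon(AV+F),\qquad V'=BV+E,\tag{2.4}$$
where $A,B$ depend on $(u,v,\theta)$ and $E,F$ on $(u,v,\theta,a,\varepsilon)$. For these four functions, a subscript $0$ denotes the value at $v=a=\varepsilon=0$. Comparing traces in the linearised layer problem gives $B_0=f_x$. After multiplying $n$ by a positive Floquet factor we have $B_0=\lambda(u)$.

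The equation $y'=\varepsilon g$ yields, on $v=0$,
$$Y_uA_0+\lambda n_2+\omega\partial_\theta n_2=0,\qquad Y_uF+n_2E=g.\tag{2.5}$$
At $u=0$ it follows that $n_2$ is a positive constant, $\langle E_0\rangle=0$ and $\langle E_a\rangle>0$. Hence $\omega\partial_\theta V_0=\lambda V_0+E_0$ has the analytic solution
$$V_0=\sum_{j\in\mathbb Z}\frac{\langle e^{-ij\theta}E_0\rangle}{ij\omega-\lambda}\,e^{ij\theta}.$$
By (2.5), $\omega\partial_\theta(n_2V_0)=g-Y_u(A_0V_0+F_0)$. Therefore
$$\langle A_0V_0+F_0\rangle=G/Y_u ,\tag{2.6}$$
and we can solve $\omega\partial_\theta\phi=1-T_u(A_0V_0+F_0)$ with $\langle\phi\rangle=0$. Differentiating $\tau$ and $W=\chi(V-V_0)$ gives (2.3) with
$$\begin{aligned}P&=T_u\big(A_0W/\chi+(A-A_0)V+F-F_0\big)+\phi_uu',\\ Q&=(\lambda(u)-\lambda(\tau))W+\chi\big((B-B_0)V+E-E_0\big)+\big(\chi_uW/\chi-\chi\,\partial_uV_0\big)u'.\end{aligned}\tag{2.7}$$
These have the stated form, with $Q_1=\chi E_a|_{v=a=\varepsilon=0}$. ∎

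### 2.1 Geometry and Dynamics in the Singular Limit

Let $s>0$ be a height attained on both sheets, so that $Y(u_\pm)=s$ with $u_-<0<u_+$. We denote the values of $\tau,\lambda,G,I$ and $X(\cdot,0)$ at $u_\pm$ by $\tau_\pm,\lambda_\pm,G_\pm,I_\pm$ and $x_\pm$. Both $I_\pm(s)$ are positive and increasing.

Suppose that the layer problem at height $s$ has no other cycle between these two. The *singular canard torus* $\mathcal T_s$ consists of the cycles with $u_-\le u\le u_+$ and the annulus at height $s$ that joins the outermost ones.

Crossing this annulus shifts the phase. At height $s$, let $p$ be the Poincaré map of the layer problem on $\theta=0$. Let $\bar g(x)$ be the mean of $g|_{a=\varepsilon=0}$ over one turn of the layer solution starting at $x$. The linearisation of $p$ at $x_+$ provides an analytic map $\mathcal X:\mathbb R\to(x_-,x_+)$ with
$$\mathcal X(\sigma+2\pi)=p(\mathcal X(\sigma)),\qquad x_+-\mathcal X(\sigma)\sim e^{\lambda_+\sigma/\omega}\quad(\sigma\to-\infty).$$
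Define the *jump map*
$$\Psi_s(\varphi)=\frac{G_+\varphi-2\pi S(\varphi)}{G_-},\qquad S(\varphi)=\sum_{j<0}\big(\bar g(\mathcal X(2\pi j-\varphi))-G_+\big)+\sum_{j\ge0}\big(\bar g(\mathcal X(2\pi j-\varphi))-G_-\big).$$
Shifting the index shows that $\Psi_s(\varphi+2\pi)=\Psi_s(\varphi)+2\pi$.

We call the height $s$ *regular* if there is no intermediate cycle, $\Psi_s'>0$ everywhere, and $I_-(s)>I_+(s)$. The last condition is the usual stability condition for canard cycles.

**Lemma 2.2.** *(a) For small $s$ there is no intermediate cycle, and $\Psi_s'\to1$ uniformly as $s\to0$.*

*(b) If $f$ does not depend on $\theta$ and $g|_{a=\varepsilon=0}=g_0(x,y)+g_1(\theta)$, then $\Psi'_s\equiv1$.*

*Proof.* We have $G_-\Psi_s'=G_++2\pi\sum_j(\bar g\circ\mathcal X)'(2\pi j-\varphi)$.

(a) The first claim holds because the fold is non-degenerate. Put $q(x)=p(x)-x$. The ratio $2\pi\mathcal X'/q(\mathcal X)$ has the limit $\log p'(x_+)/(p'(x_+)-1)=1+o(1)$ at $\sigma=-\infty$. Under $\sigma\mapsto\sigma+2\pi$ it is multiplied by $p'q/(q\circ p)=1+O(|q|)$. Along an orbit, $\sum|q|=x_+-x_-=o(1)$. Thus the ratio is $1+o(1)$ uniformly.

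Since $G_u(0)>0$, we have $\bar g_x\neq0$ at the fold. The sum above, with its factor $2\pi$, therefore equals $(G_--G_+)(1+o(1))$. As $G_+/G_-\to-1$, the claim follows.

(b) Here $\mathcal X(\omega t)$ solves the layer equation, so $2\pi(\bar g\circ\mathcal X)'(\sigma)=g_0(\mathcal X(\sigma+2\pi),s)-g_0(\mathcal X(\sigma),s)$. The sum telescopes to $G_--G_+$. ∎

### 2.2 The Reduced Problem in Complex Time

Set $R(\tau)=\operatorname{Re}(I(\tau)-i\omega\tau)$. We use regions made of horizontal segments,
$$\Omega=\{\gamma(H)+\sigma:\ 0\le H\le H_*,\ -L_-(H)\le\sigma\le L_+(H)\},$$
where $\gamma$ and $L_\pm>0$ are $C^1$, $\gamma(0)=0$ and $\operatorname{Im}\gamma(H)=H$. Put $\tau_*=\gamma(H_*)$. We call $\kappa=R(\tau_*)$ the *level* of $\Omega$, and we require the following.

- **(A1)** $X$ and $Y$ extend holomorphically to a simply connected domain $U\supset J$ which is symmetric under conjugation. There, $(X_u,Y_u)\neq(0,0)$, the vector field is holomorphic near the complex cycles, and $G\ne0$ for $u\ne0$. The real inverse of $T$ continues from the real segment of $\Omega$ to a continuous branch $\Omega\to U$. We denote its value at $\tau_*$ by $u_*$.
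- **(A2)** $\operatorname{Re}\lambda(\gamma(H)+\sigma)$ has the sign of $\sigma$, and $\lambda_u\neq0$ along $\gamma$.
- **(A3)** $R(\gamma(H)\pm L_\pm(H))>\kappa$ for all $H$.

By (A2), $\lambda(\gamma(H))=i\nu(H)$ with $\nu$ real. We call $\Omega$ *non-resonant* if $\nu<\omega$ throughout. We call it *resonant* if $\nu$ first reaches $\omega$ at $H_*$ and one of the following holds.

- **(R1)** $f$ does not depend on $\theta$, and $\langle e^{-i\theta}(f_xf_1+f_yg)\rangle\ne0$ at $u=u_*$, $a=\varepsilon=0$.
- **(R2)** $Y_u(u_*)=0$ and $Y_{uu}(u_*)\neq0$.

The cycle $u_*$ has multiplier $e^{2\pi\lambda/\omega}=1$. Without symmetry such a cycle is generically a fold, which is case (R2). Case (R1) covers periodically forced planar systems. There $Y_u(u_*)\ne0$, because $f_xX_u+f_yY_u=0$ and $f_x=i\omega$.

If $Y_u=0$, then $X_u$ is a non-zero periodic solution of the variational equation, so $\lambda\in i\omega\mathbb Z$. Hence $T_u\neq0$ except at the point $u_*$ in case (R2). Differentiating along $\gamma$ for $H<H_*$ gives
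$$\dot\lambda=\frac{i\nu'}{\gamma'},\qquad \nu'>0,\qquad\frac{d}{dH}R(\gamma(H))=\omega-\nu(H).\tag{2.8}$$
In particular $\kappa>0$, and for a resonant region $\kappa=\int_0^\omega H\,d\nu$.

A non-resonant region always exists. Indeed $\dot\lambda(0)>0$, so one can take $L_\pm$ small and constant, and then $H_*$ much smaller.

**Assumption 3** (Accessible resonance). There is a resonant region.

## 3 Main Results

Fix an interval $[\tau_L,\tau_R]\subset T(J)$ whose interior contains all real values of $\tau$ under consideration. We define the attracting slow manifold as the forward image of the circle $\{\tau=\tau_L,W=0\}$, and the repelling one as the backward image of $\{\tau=\tau_R,W=0\}$. Up to the section $\Sigma=\{\tau=0\}$ they are graphs $W=w^-(\tau,\theta)$ and $W=w^+(\tau,\theta)$. Their distance on $\Sigma$ is
$$d(\theta,a)=w^-(0,\theta)-w^+(0,\theta).$$
Lemma 4.1 provides a constant $c_1>0$ and a value $a_c(\varepsilon)=O(\varepsilon)$ such that
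$$\langle d(\cdot,a_c)\rangle=0,\qquad d(\theta,a)=d(\theta,a_c)+c_1\varepsilon^{-1/2}(a-a_c)(1+o(1)).\tag{3.1}$$
Here and below $|a-a_c|\le C\varepsilon^2$, with $C$ arbitrary but fixed; see also Remark 4.2.

Let $\Pi$ be the return map to $\Sigma$. Solutions that jump near the height $s$ are parametrised on $\Sigma$ by $\theta$ and
$$\zeta=\varepsilon\,e^{I_+(s)/\varepsilon}\,\big(W-w^+(0,\theta)\big)>0 .$$

**Theorem 3.1** (Explosion of invariant tori). *Let Assumptions 1–2 hold, and let $\kappa$ be the level of a non-resonant or resonant region. Fix $k\in\mathbb N$ and a compact interval of regular heights with $I_+(s)<\kappa$. For all sufficiently small $\varepsilon$ and all $s$ in this interval, system (2.1) with*
$$a=a(s,\varepsilon):=a_c(\varepsilon)+c_1^{-1}\varepsilon^{-1/2}e^{-I_+(s)/\varepsilon}$$
*has a normally hyperbolic invariant $C^k$ torus. It attracts all points of $\Sigma$ with $1/2\le\zeta\le2$, and it converges to $\mathcal T_s$ in the Hausdorff distance as $\varepsilon\to0$.*

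The reflection $(x,\theta,t)\mapsto(-x,-\theta,-t)$ preserves the assumptions, up to the sign of $a$, and exchanges $I_-$ and $I_+$. The difference $I_--I_+$ is analytic in $\sqrt s$. With Lemma 2.2 we obtain the following consequence, which involves no hypothesis in the complex domain.

*If Assumptions 1–2 hold and $I_-\not\equiv I_+$, then there is an $s_0>0$ such that every $\mathcal T_s$ with $0<s<s_0$ is a limit of attracting, or of repelling, normally hyperbolic invariant tori.*

To describe the end of the explosion, put
$$k_1=\omega/\lambda_+,\qquad k_2=k_1G_+/|G_-| .$$

**Theorem 3.2** (Breakdown). *Let Assumptions 1–3 hold, and let $\kappa$ be the level of the resonant region. Each of the following assertions holds for all sufficiently small $\varepsilon$.*

*(a) (Splitting). There are $\Delta_\varepsilon>0$ and $\theta_\varepsilon$ such that $\varepsilon\log\Delta_\varepsilon\to-\kappa$ and, in every $C^k$ norm,*
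$$d(\theta,a_c)=c_1\varepsilon^{-1/2}\Delta_\varepsilon\big(\cos(\theta-\theta_\varepsilon)+o(1)\big).$$
*Put $\mu=(a-a_c)/\Delta_\varepsilon$. For fixed $|\mu|<1$ the slow manifolds meet in $\Sigma$ at exactly two points, transversally. For fixed $|\mu|>1$ they do not meet there.*

*(b) (No tori beyond the threshold). Let $\mathcal S$ be a compact interval of regular heights with $I_+>\kappa$. Let $\Sigma_{\mathcal S}\subset\Sigma$ be the annulus of points with $\zeta=1$ for some $s\in\mathcal S$. For every $a$, the angles of the points of $\Sigma_{\mathcal S}\cap\Pi(\Sigma_{\mathcal S})$ lie in at most two intervals of exponentially small length. In particular, no invariant closed curve winds around $\Sigma_{\mathcal S}$.*

*(c) (Horseshoes). Fix a regular height $s$ with $I_+(s)>\kappa$, a number $|\mu|<1$ and an integer $k\ge2$. Then $\Pi$ has a hyperbolic set on which it is conjugate to the full shift on $k$ symbols. Its orbits jump at height $s+o(1)$.*

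*(d) (Strange attractors). For each such $s$ there is a set of parameters $a$ of positive Lebesgue measure, with $\mu=-1+o(1)$, for which $\Pi$ has an attractor carrying an SRB measure with a positive Lyapunov exponent. Its orbits jump at height $s+o(1)$.*

*(e) (Breakdown value). Suppose that $I_+(s_*)=\kappa$ at a regular height $s_*$, and that $\Psi'_{s_*}\equiv1$. Let $K=k_1+k_2$ at $s_*$. Fix $\mu>1$ and define $s$ by $a=a(s,\varepsilon)$, so that $s\to s_*$. If $\mu>\sqrt{1+K^2}$, there is an attracting normally hyperbolic torus which meets $\Sigma$ in a graph $\zeta=\zeta(\theta)$. If $\mu<\sqrt{1+K^2}$, then $\Pi$ has no continuous invariant graph in any fixed compact range of $\zeta>0$.*

Under Assumption 3, the bound $I_+<\kappa$ in Theorem 3.1 is therefore sharp. In case (R2) no non-vanishing condition on a Melnikov or Stokes constant is needed.

## 4 Proof of Theorems 3.1 and 3.2

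Sections 4.1–4.2 express the return map in terms of $d$. Sections 4.3–4.5 determine $d$, and Section 4.6 combines the two.

The angle ranges over a fixed complex strip, which may be narrowed finitely many times. All functions are holomorphic in the initial data and in $a$, so Cauchy's inequalities turn uniform estimates into estimates for derivatives. The letters $c,C$ denote positive constants independent of $\varepsilon$.

### 4.1 Passage along the Limit Cycle Manifold

**Lemma 4.1.** *There is an $\alpha_0\in\mathbb R$ such that the following hold uniformly for $a=\varepsilon\alpha_0+\varepsilon^2\beta$ with $\beta\in\mathbb C$ bounded.*

*(a) The graphs $w^\pm=O(\varepsilon)$ exist, and $d=\varepsilon^{3/2}(c_1\beta+c_2+o(1))$ with real constants $c_1>0$ and $c_2$.*

*(b) Let $\tau_1$ be bounded away from $0$, and put $z=W-w^\pm$, with the sign of $\tau_1$. Suppose that $z(\tau_1)$ or $z(0)e^{I(\tau_1)/\varepsilon}$ is $O(\sqrt\varepsilon)$. Then, for real $\tau$ between $0$ and $\tau_1$,*
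$$\theta(\tau)=\theta(0)+\frac{\omega\tau}{\varepsilon}+\Theta(\tau)+o(1),\qquad z(\tau)=z(0)\exp\Big(\frac{I(\tau)}{\varepsilon}+\Xi(\tau)+o(1)\Big),\tag{4.1}$$
*where $\Theta$ and $\Xi$ are real functions of $\tau$ alone.*

*Proof.* Choose $\alpha_0$ so that $\langle Q_0+\alpha_0Q_1\rangle=0$ at $\tau=W=0$. Then
$$\omega\partial_\theta W_1=\lambda W_1+Q_0|_{W=0}+\alpha_0Q_1$$
has an analytic solution $W_1(\tau,\theta)$. With $\widetilde W=W-\varepsilon W_1$ and $\tau$ as independent variable, (2.3) becomes
$$\begin{aligned}\varepsilon\,d\theta/d\tau&=\omega+\varepsilon h_0+O(|\widetilde W|+\varepsilon^2),\\ \varepsilon\,d\widetilde W/d\tau&=\big(\lambda+\varepsilon h_1+O(|\widetilde W|+\varepsilon^2)\big)\widetilde W+\varepsilon^2\big(\beta Q_1+h_2+O(\varepsilon)\big),\end{aligned}$$
where the $h_i$ depend only on $(\tau,\theta)$. Integration by parts gives $\int(h_i-\langle h_i\rangle)\,d\tau=O(\varepsilon+\int|\widetilde W|\,d\tau)$. So the first formula in (4.1) holds with $\Theta=\int_0^\tau\langle h_0\rangle$, as long as
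$$\varepsilon^{-1}\textstyle\int|\widetilde W|\,d\tau\le\varepsilon^{1/4}.\tag{4.2}$$

Consider solutions that start at $\tau_L$ with $W=0$. We have $\lambda\le c\tau$ for $\tau\le0$. While (4.2) holds, variation of constants therefore gives
$$\widetilde W=O\big(\varepsilon^{3/2}+\varepsilon e^{-c(\tau-\tau_L)/\varepsilon}\big).\tag{4.3}$$
This bounds the left side of (4.2) by $O(\sqrt\varepsilon)$, so both estimates persist up to $\tau=0$. The map from the initial angle to $\theta(\tau)$ is a rotation up to $o(1)$, and hence invertible. The solutions thus form a graph $w^-$, and (4.3) also bounds $\partial_\theta(w^--\varepsilon W_1)$. Up to an exponentially small term,
$$(w^--\varepsilon W_1)(0,\theta)=\varepsilon\int_{\tau_L}^0e^{-I(\tau)/\varepsilon+O(|\tau|)+o(1)}\big(\beta Q_1+h_2+O(\varepsilon)\big)\,d\tau .$$
The weight has width $\sqrt\varepsilon$, while $\theta$ oscillates on the scale $\varepsilon$. To leading order we may therefore replace $\beta Q_1+h_2$ by its mean at $\tau=0$. The same argument in reverse time applies to $w^+$. This proves (a), with $c_1=(2\pi/\dot\lambda(0))^{1/2}\langle Q_1\rangle(0)$.

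Subtracting the invariance equation of $w^\pm$ gives $\varepsilon\,dz/d\tau=(\lambda+\varepsilon h_1+\mathcal R)z$. Here $\mathcal R$ is bounded by $C|z|$ plus the right side of (4.3), or its analogue for $w^+$. A bound $|z|\le C\sqrt\varepsilon\,e^{(I(\tau)-I(\tau_1))/\varepsilon}$ implies $\int|z|\,d\tau=O(\varepsilon^{3/2})$. It therefore implies (4.2) and (4.1), with $\Xi=\int_0^\tau\langle h_1\rangle$. Conversely, (4.1) reproduces this bound with a constant independent of $C$. Assertion (b) follows by continuation. ∎

By Cauchy's inequality $\partial_\beta d=\varepsilon^{3/2}(c_1+o(1))$. This defines $a_c$ and proves (3.1).

**Remark 4.2.** No canards are lost by restricting $a$. Let $\hat a=a-\varepsilon\alpha_0$ satisfy $\varepsilon^2\ll|\hat a|\ll1$, and solve $\omega\partial_\theta W_2=Q_1(0,\theta)-\langle Q_1\rangle(0)$. By (2.7), the flow crosses the surface $W=\varepsilon W_1+\hat aW_2$ with speed
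$$\hat a\big(\langle Q_1\rangle(0)+O(|\tau|+|a|+\varepsilon)\big)+O(\varepsilon^2),$$
which has one sign near the fold. Solutions arriving along the attracting cycles lie on the downstream side of this surface, and solutions leaving along the repelling cycles lie on the upstream side. No passage through the fold can do both.

### 4.2 The Return Map

Put $\mathfrak d(\theta)=\varepsilon e^{I_+/\varepsilon}d(\theta,a)$ and $\delta=e^{-(I_--I_+)/\varepsilon}$.

**Proposition 4.3.** *For $s$ in a compact set of regular heights and $\zeta$ in a compact subset of $(0,\infty)$, the map $\Pi:(\theta,\zeta)\mapsto(\bar\theta,\bar\zeta)$ is given by*
$$\bar\theta=\Psi_s(\theta+\vartheta_+-k_1\log\zeta)-k_2\log\zeta+\vartheta_-+o(1),\qquad\bar\zeta=\mathfrak d(\bar\theta)+\delta\,\mathcal B(\theta,\zeta,\beta).\tag{4.4}$$
*The phases $\vartheta_\pm\in\mathbb R/2\pi\mathbb Z$ depend only on $s$ and $\varepsilon$. On a fixed complex neighbourhood in $(\theta,\zeta,\beta)$, the term $o(1)$ is uniformly small and $\mathcal B$ is bounded.*

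*Proof.* We follow the successive intersections $(x_j,y_j)$ of a solution with the plane $\theta=0$.

*Step 1: coordinates on this plane.* Near $(x_\pm,s)$ the curve $W=0$ is a graph $x=x^\varepsilon_\pm(y)$. Put $\xi^\pm=x-x_\pm^\varepsilon(y)$. If $W=o(1)$ and $\tau-\tau_\pm=O(\varepsilon\log\varepsilon)$, then (2.2) gives
$$\xi^\pm=\mp c_\pm\varepsilon W(1+o(1)),\qquad y=s+G_\pm(\tau-\tau_\pm)+\varepsilon y_\pm+o(\varepsilon),\tag{4.5}$$
with constants $c_\pm>0$ and $y_\pm$. Let $p'_\pm=e^{2\pi\lambda_\pm/\omega}$. Since $W'=O(\varepsilon)$ on $W=0$, one turn acts as
$$\begin{aligned}\xi^\pm_{j+1}&=p'_\pm\,\xi_j^\pm\big(1+O(|\xi_j^\pm|+|y_j-s|+\varepsilon)\big)+O(\varepsilon^2),\\ y_{j+1}&=y_j+\frac{2\pi\varepsilon}{\omega}\big(\bar g(x_j)+O(|y_j-s|+\varepsilon)\big).\end{aligned}\tag{4.6}$$
Choose $j_1<0<j_2$ such that $(p'_+)^{j_1}$ and $(p'_-)^{j_2}$ are of order $\varepsilon^{3/2}$.

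*Step 2: departure.* By Lemma 4.1(b), we can number the intersections so that
$$\tau_{j_1}=\tau_++\frac{\varepsilon}{\omega}\big(2\pi j_1-\theta-\vartheta+o(1)\big),$$
where $\vartheta\in[0,2\pi)$ is congruent to $\omega\tau_+/\varepsilon+\Theta(\tau_+)$. (For complex data one passes between real $\tau$ and the plane by flowing for a bounded complex time. This affects only the $o(1)$ terms.) At this point $z$ is of order $\sqrt\varepsilon$, so $W=z(1+o(1))$. From (4.1) and (4.5),
$$\xi^+_{j_1}=-e^{(2\pi j_1-\varphi)/k_1+o(1)},\qquad y_{j_1}=s+\frac{\varepsilon G_+}{\omega}\big(2\pi j_1-\varphi-k_1\log\zeta+\mathrm{const}+o(1)\big),$$
where $\varphi=\theta+\vartheta_+-k_1\log\zeta$ and $\vartheta_+=\vartheta-k_1(\log c_++\Xi(\tau_+))$.

*Step 3: the jump.* For $j_1\le j\le j_2$ we have $y_j-s=O(\varepsilon\log\varepsilon)$. Fix a large $j_0$. The relative errors in the first line of (4.6), summed over $j_1\le j\le-j_0$, amount to $O((p'_+)^{-j_0})+o(1)$. Since $j_0$ is arbitrary,
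$$x_j=\mathcal X(2\pi j-\varphi)+o(1)\quad\text{for each fixed }j .$$
The same line gives $|\xi_j^+|\le C(p'_+)^j$ for $j_1\le j\le-j_0$ and $|\xi^-_j|\le C(p'_-)^j$ for $j_0\le j\le j_2$. Summing the second line of (4.6) now yields
$$y_{j_2}=y_{j_1}+\frac{2\pi\varepsilon}{\omega}\big(j_2G_--j_1G_++S(\varphi)+o(1)\big).$$

*Step 4: return.* At $j=j_2$ we have $W=O(\sqrt\varepsilon)$. By (4.5),
$$\frac{\omega}{\varepsilon}(\tau_{j_2}-\tau_-)=2\pi j_2-\Psi_s(\varphi)+k_2\log\zeta+\mathrm{const}+o(1).$$
Lemma 4.1(b) gives the formula for $\bar\theta$. It also shows that on $\Sigma$
$$W-w^-=O\big(\sqrt\varepsilon\,e^{-I(\tau_{j_2})/\varepsilon}\big)=O\big(\varepsilon^{-1}e^{-I_-/\varepsilon}\big).$$
Since $W-w^+=d+(W-w^-)$, the formula for $\bar\zeta$ follows. ∎

### 4.3 Slow Manifolds in Complex Time

In Sections 4.3–4.5 we take $a=a_c$. Put $m=1$ in case (R1) and $m=2$ in case (R2). We add one condition on $n_2$ in Proposition 2.1: at $u_*$ it equals $0$ in case (R1), and $1/X_u$ in case (R2). Then $n$ is holomorphic over $\Omega$. In case (R1), the functions $A,B$ do not depend on $\theta$, and $A_0(u_*)=0$ by (2.5).

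Let $\rho=|u-u_*|$. Near $u_*$ we have $|\tau-\tau_*|\asymp\rho^m$, $|\chi|\asymp\rho$ and $T_uA_0=O(\rho)$. The function $V_0$ has at most a simple pole at $u_*$, so $\phi$ is holomorphic there. If $|W|\le1$ and $\rho^{m+1}\ge\varepsilon$, then
$$V=O(1/\rho),\qquad v=O(\varepsilon/\rho),\qquad u'=O(\varepsilon\rho^{1-m}).$$
Substituting in (2.7) gives
$$|P|\le C\big(|W|+\varepsilon|\tau-\tau_*|^{-1-1/m}\big),\qquad|Q|\le C\varepsilon|\tau-\tau_*|^{-1}.\tag{4.7}$$

Fix a large constant $M$, and let $H_1=H_*-M\varepsilon^{m/(m+1)}$. For $0\le H\le H_1$ put
$$h=H_*-H,\qquad\ell=h+|\sigma|,\qquad\eta=\varepsilon h^{-1-1/m}\le M^{-1},\qquad\sigma_0=h\sqrt\eta .$$
At the point $\gamma(H)+\sigma$ we have $|\tau-\tau_*|\asymp\ell$ and
$$|\dot\lambda|\le C\ell^{1/m-1},\qquad|\operatorname{Re}\lambda|\ge c|\sigma|\,\ell^{1/m-1}.\tag{4.8}$$
To check the lower bound, note that $\operatorname{Re}\dot\lambda\asymp|\dot\lambda|$ on $\gamma$ by (2.8). This covers $|\sigma|\le ch$. For the other points near $\tau_*$, use $\lambda-i\omega\sim\mathrm{const}\,(\tau-\tau_*)^{1/m}$. In the closed half-plane below $\tau_*$, the real part of this leading term vanishes only on the ray tangent to $\gamma$. The remaining points are covered by (A2) and compactness.

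For a non-resonant region we set $m=h=1$ and $H_1=H_*$. Then (4.8) holds, and so does (4.7) with $|\tau-\tau_*|$ replaced by $1$.

**Lemma 4.4.** *Let $M$ be large and $\varepsilon$ small. For $L$ near $L_-(H)$, the image of $\{W=0\}$ under the time $L/\varepsilon$ flow of (2.3) contains a holomorphic graph $W=\hat w^-(\tau,\theta,L)$ over $|\tau-\gamma(H)|\le\sigma_0$. At $\tau=\gamma(H)$ and $L=L_-(H)$,*
$$|\hat w^-|\le C\sqrt\eta,\qquad|\hat w^-_\tau|\le C/h,\qquad|\hat w^-_L|\le e^{(R(\gamma(H))-\kappa-c)/\varepsilon}.\tag{4.9}$$
*The solutions that reach the graph at $t=0$ satisfy $|W|\le1$ and $|\tau-\gamma(H)-\varepsilon t|\le3\sigma_0$. The backward flow, with $L$ near $L_+(H)$, gives a graph $\hat w^+$ with the same properties. The constants do not depend on $M$.*

*Proof.* Put $\sigma=\varepsilon t\in[-L,0]$. Start at $W=0$ and $\tau=\tau_0-L$, where $|\tau_0-\gamma(H)|\le2\sigma_0$. As long as $|W|\le1$ and $|\tau-\gamma(H)-\sigma|\le3\sigma_0$, estimates (4.7) and (4.8) give
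$$\varepsilon\frac{d|W|}{d\sigma}\le\ell^{1/m-1}(C\sigma_0-c|\sigma|)\,|W|+\frac{C\varepsilon}{\ell}.$$
Consider the increasing function $b(\sigma)=\varepsilon\ell^{-1/m}/(|\sigma|+\sigma_0)$, for which $b(0)=\sqrt\eta$. A large multiple of $b$ is a supersolution where $c|\sigma|\ge2C\sigma_0$. On the rest of the interval Gronwall's inequality applies, because $\sigma_0^2h^{1/m-1}=\varepsilon$ and $\sigma_0/h=\sqrt\eta$. Hence $|W|+|P|\le Cb$, and
$$|\tau-\tau_0-\sigma|\le C\int b\,d\sigma\le C\sigma_0\sqrt\eta\,\log(1/\eta)\le\sigma_0/10 .$$
The assumed bounds therefore persist. The holomorphic map $\tau_0\mapsto\tau|_{\sigma=0}$ is within $\sigma_0/10$ of the identity. By Rouché's theorem it can be inverted over the disc of radius $\sigma_0$. This gives the graph and the first two bounds in (4.9).

The graph satisfies
$$\varepsilon\hat w_L+\varepsilon(1+P)\hat w_\tau+\omega\hat w_\theta=\lambda\hat w+Q,\tag{4.10}$$
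with the sign of the first term reversed for $\hat w^+$. Consider the determinant formed by the vector field and the tangent vectors $\partial_{\tau_0},\partial_\theta$ of the moving surface. Up to sign it equals $Q$ initially and $\varepsilon\hat w_L\,\partial\tau/\partial\tau_0$ at the end. By Liouville's formula its growth rate is the divergence
$$\lambda+Q_W+\varepsilon P_\tau=\lambda+O(\varepsilon/h).$$
The real part of the time integral of the divergence is $\big(R(\gamma(H))-R(\gamma(H)-L)+o(1)\big)/\varepsilon$. The last bound in (4.9) follows from (A3). ∎

Define
$$D(H,\theta)=\hat w^-(\gamma(H),\theta,L_-(H))-\hat w^+(\gamma(H),\theta,L_+(H)).$$
Subtract the two equations (4.10), and use $P=O(\sqrt\eta)$ and $|Q_W|+\varepsilon|P_W\hat w^+_\tau|=O(\varepsilon/h)=O(\eta)$. This gives
$$\varepsilon\partial_HD=\gamma'\,(i\nu D-\omega\partial_\theta D)+p_1D+p_2\partial_\theta D+p_3,\tag{4.11}$$
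where $|p_1|+|p_2|\le C\sqrt\eta$ and $|p_3|\le e^{(R(\gamma(H))-\kappa-c)/\varepsilon}$.

### 4.4 Dynamics near the Resonance

The next lemma shows that the two graphs cannot agree near $\tau_*$.

**Lemma 4.5.** *For a resonant region and fixed large $M$,*
$$D(H_1,\theta)=D(H_1,0)\,e^{i\theta}+o(1),\qquad\liminf_{\varepsilon\to0}|D(H_1,0)|>0 .$$

*Proof.* At $H=H_1$ we have $\lambda\to i\omega$ and $\varepsilon/h\to0$. So (4.10) gives $\partial_\theta(e^{-i\theta}\hat w^\pm)=o(1)$, which is the first claim.

Suppose that $D(H_1,0)\to0$ along a sequence $\varepsilon\to0$. Consider the solutions through the two graphs at $\tau=\gamma(H_1)$, $\theta=0$, $t=0$. We take the first for $t\le0$ and the second for $t\ge0$. Rescale by
$$r=\varepsilon^{1/(m+1)},\qquad\lambda(u)=i\omega+r\xi,\qquad V=r^{-1}Ze^{i\theta},\qquad\tilde t=rt .$$
By Lemma 4.4 and (4.8), $Z$ is bounded, $\xi$ is locally bounded, and
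$$\tilde t\,\operatorname{Re}\xi\ge c\,|\tilde t|^{1+1/m}\quad\text{for large }|\tilde t|.\tag{4.12}$$
The values of $(\xi,Z)$ on the two halves differ by $o(1)$ at $\tilde t=0$. Equations (2.4) become
$$\frac{d\xi}{d\tilde t}=\lambda_u\,r^{m-2}\big(AZe^{i\theta}+rF\big),\qquad\frac{dZ}{d\tilde t}=\xi Z+r^{-1}(B-B_0)Z+Ee^{-i\theta},$$
where $v=r^mZe^{i\theta}$ and $\theta=\omega\tilde t/r$.

The right sides are locally bounded; for $m=1$ this uses $A_0(u_*)=0$. A subsequence therefore converges locally uniformly on $\mathbb R$. By the Riemann–Lebesgue lemma, the limit solves the averaged equations. Put $E_*=\langle e^{-i\theta}E_0\rangle$ and $A_*=\langle e^{i\theta}A_0\rangle$, both evaluated at $u_*$.

*Case (R1).* Here $E_0=X_ug-Y_uf_1$, which at $u_*$ is a non-zero multiple of $f_xf_1+f_yg$. Thus $E_*\neq0$. Since $A$ and $B$ do not depend on $\theta$, the terms involving them carry a factor $e^{i\theta}$ or $e^{2i\theta}$ and average to zero. The limit satisfies
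$$\xi=\xi_0+c_0\tilde t,\qquad dZ/d\tilde t=\xi Z+E_*,$$
with $\operatorname{Re}c_0>0$ by (4.12). Multiply by the integrating factor and integrate over $\mathbb R$. As $Z$ is bounded,
$$0=E_*\int_{\mathbb R}e^{-\xi_0\tilde t-c_0\tilde t^2/2}\,d\tilde t .$$
A Gaussian integral does not vanish, so this is a contradiction.

*Case (R2).* The right side of (2.6) has a pole at $u_*$. The left side equals $-A_*E_*/(\lambda-i\omega)+O(1)$. Hence $A_*E_*\neq0$. The limit equations
$$d\xi/d\tilde t=\lambda_uA_*Z,\qquad dZ/d\tilde t=\xi Z+E_*$$
integrate to $d\xi/d\tilde t=\xi^2/2+c_3\tilde t+c_4$, with $c_3=\lambda_uA_*E_*\ne0$. Then $\psi=\exp(-\frac12\int_0^{\tilde t}\xi)$ solves the Airy equation $\psi''=-\frac12(c_3\tilde t+c_4)\psi$. By (4.12), it decays faster than any exponential in both directions.

Its Fourier transform solves a first order equation, so $\hat\psi(k)=\hat\psi(0)\exp(\text{an odd polynomial in }k)$. Thus $\hat\psi(k)\hat\psi(-k)=\hat\psi(0)^2$. Letting $k\to\infty$ gives $\hat\psi\equiv0$, which contradicts $\psi(0)=1$. ∎

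### 4.5 The Splitting on the Real Section

**Proposition 4.6.** *For a non-resonant or resonant region of level $\kappa$, we have $|d(\cdot,a_c)|\le e^{-(\kappa-o(1))/\varepsilon}$ on a complex strip. For a resonant region, the formula in Theorem 3.2(a) holds on a complex strip.*

*Proof.* By (A3), $I(\pm L_\pm(0))>\kappa$. Lemma 4.1(b) therefore gives
$$D(0,\theta)-d(\theta,a_c)=O(e^{-(\kappa+c)/\varepsilon})\tag{4.13}$$
for real $\theta$. Both functions are bounded on a strip. By the three lines theorem, (4.13) holds on a narrower strip with a smaller $c$. It remains to estimate $D(0,\cdot)$.

Let $\mathcal E_j(H)$ be the Fourier coefficients of $e^{(\kappa-R(\gamma(H)))/\varepsilon}D(H,\cdot)$. We have $\operatorname{Re}\big(i\gamma'(\nu-j\omega)\big)=j\omega-\nu$. So (4.11) and (2.8) give
$$\varepsilon\,\mathcal E_j'=\big((j-1)\omega+i s_j(H)\big)\mathcal E_j+\mathcal F_j,\qquad s_j\in\mathbb R .$$
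For a small $b_0>0$, set
$$N_j=(1+|j|)\cosh(2b_0j)\,|\mathcal E_j|^2,\qquad N_\perp=\sum_{j\ne1}(1+|j|)N_j .$$
Parseval's identity on the lines $\operatorname{Im}\theta=\pm b_0$ shows that
$$\sum_j\cosh(2b_0j)\,|\mathcal F_j|^2\le C\eta\,(N_\perp+N_1)+e^{-c/\varepsilon}.$$

Fix $\Lambda>1$, and consider the indefinite forms
$$q_+=2\sum_{j\ge1}N_j-\sum_{j\le0}N_j,\qquad q_-=\sum_{j\le1}N_j-\Lambda\sum_{j\ge2}N_j .$$
We have $|j-1|\ge(1+|j|)/3$ for $j\neq1$, and $\eta\ge c\varepsilon$. The Cauchy–Schwarz inequality then gives
$$\pm\varepsilon q_\pm'\ge cN_\perp-C\Lambda\sqrt\eta\,(N_\perp+N_1)-e^{-c/\varepsilon}.$$
Moreover, $2N_1\le q_++N_\perp$ and $N_1\le q_-+\Lambda N_\perp$. Choose $M$ so large, depending on $\Lambda$, that the term $cN_\perp$ absorbs all other multiples of $N_\perp$. Then
$$\varepsilon q_+'\ge-C_\Lambda\sqrt\eta\,q_+-e^{-c/\varepsilon},\qquad\varepsilon q_-'\le C'_\Lambda\sqrt\eta\,q_-+e^{-c/\varepsilon}.\tag{4.14}$$

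Now $\int_0^{H_1}\sqrt\eta\,dH=O(\sqrt\varepsilon\,|\log\varepsilon|)$, and $\kappa-R(\gamma(H_1))=O(\varepsilon)$ by (2.8). Hence $q_+(H_1)\le C$. In the resonant case Lemma 4.5 also gives $q_-(H_1)\ge c$. Integrating (4.14) from $H_1$ down to $0$ yields
$$q_+(0)\le e^{o(1/\varepsilon)},\qquad\text{and, in the resonant case,}\qquad q_-(0)\ge e^{-o(1/\varepsilon)}.$$

At $H=0$ the function $D$ is real, so $N_{-j}=N_j$. Also $N_0\le e^{-c/\varepsilon}$, by (4.13) and the definition of $a_c$. Therefore
$$q_+(0)=\sum_{j\ge1}N_j-N_0,\qquad q_-(0)=2N_1+N_0-(\Lambda-1)\sum_{j\ge2}N_j .$$
The first identity gives the upper bound. In the resonant case the second gives $N_1\ge e^{-o(1/\varepsilon)}$ and $\sum_{j\ge2}N_j\le3N_1/(\Lambda-1)$.

The function $D(0,\cdot)$ depends on neither $\Lambda$ nor $M$, and $\Lambda$ is arbitrary. So its first harmonic dominates and has size $e^{-(\kappa+o(1))/\varepsilon}$. By (4.13) the same is true of $d(\cdot,a_c)$. Its first harmonic defines $\Delta_\varepsilon$ and $\theta_\varepsilon$. ∎

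### 4.6 Proof of the Theorems

Write $\bar\theta=\Phi(\theta,\zeta)$ for the first component of (4.4). Since $\Psi'_s>0$,
$$\zeta\,\Phi_\zeta\le-k_2+o(1).\tag{4.15}$$
The phases $\vartheta_\pm$ and $\theta_\varepsilon$ range over a compact set, so the arguments below are uniform in them.

*Proof of Theorem 3.1.* By (3.1) and Proposition 4.6, $\mathfrak d=1+o(1)$ at $a=a(s,\varepsilon)$. Thus $\Pi$ is $C^k$-close to a map which collapses the annulus $1/2\le\zeta\le2$ onto the circle $\zeta=1$ and restricts to a diffeomorphism of that circle. The graph transform [14] gives a normally hyperbolic invariant $C^k$ graph which attracts the annulus. Its saturation under the flow is the required torus. The estimates in the proof of Proposition 4.3 show that it converges to $\mathcal T_s$. ∎

*Proof of Theorem 3.2.* Assertion (a) follows from Proposition 4.6 and (3.1). It shows that
$$\mathfrak d=\mathcal N\,\mathcal D(\theta,\mu),\qquad\mathcal D=\mu(1+o(1))+\cos(\theta-\theta_\varepsilon)+o(1),\qquad\mathcal N=c_1\sqrt\varepsilon\,\Delta_\varepsilon e^{I_+/\varepsilon}.$$
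If $I_+>\kappa$, then $\mathcal N$ is exponentially large.

(b) At a point of $\Sigma_{\mathcal S}\cap\Pi(\Sigma_{\mathcal S})$, both $W-w^+$ and $W-w^-$ are $O(e^{-(\kappa+c)/\varepsilon})$. Hence $\mathcal D$ is exponentially small there. This forces $|\mu|\le2$. Then $\mathcal D(\cdot,\mu)$ is $C^2$-close to a shifted cosine, and the claim follows.

(c) Let $\theta_0$ be one of the two simple zeros of $\mathcal D$. Near $\theta_0$ use the coordinates
$$\xi_1=\mathfrak d(\theta),\qquad\xi_2=(\zeta-\mathfrak d(\theta))/\sqrt\delta$$
on the rectangle $[1,\zeta_1]\times[-1,1]$, where $k_2\log\zeta_1>2\pi(k+2)$. There $\theta=\theta_0+O(1/\mathcal N)$. By (4.15), $\partial\bar\theta/\partial\xi_1\le-c$, and $\bar\theta$ makes more than $k+1$ turns as $\xi_1$ crosses $[1,\zeta_1]$. Moreover $\partial\bar\theta/\partial\xi_2=O(\sqrt\delta)$, and $\bar\xi_2=O(\sqrt\delta)$ in $C^1$.

So $k$ disjoint strips are mapped fully across the rectangle. On each of them, $\xi_1$ and $\bar\xi_2$ are functions of $(\bar\xi_1,\xi_2)$ with derivatives $O(1/\mathcal N+\sqrt\delta)$. These estimates imply the Conley–Moser conditions [21], which give the hyperbolic horseshoe.

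(d) For $\mu$ near $-1$, let $\theta_m(\mu)$ be the maximum point of $\mathcal D(\cdot,\mu)$. For each $\zeta\in[1,\zeta_1]$, the equation $\bar\zeta=\zeta$ with $\theta$ and $\bar\theta$ replaced by $\theta_m(\mu)$ reads
$$\mathcal N\,\mathcal D(\theta_m(\mu),\mu)+\delta\mathcal B=\zeta .$$
It has a unique solution $\mu(\zeta)=-1+o(1)$, which is continuous in $\zeta$. By (4.15), some $\zeta$ also satisfies $\Phi(\theta_m,\zeta)=\theta_m$ modulo $2\pi$. We obtain a parameter $\mu_0$ and a fixed point $(\theta_0,\zeta_0)$ of $\Pi$ at which $\mathcal D_\theta=0$. Let $\mathcal B_0$ be the value of $\mathcal B$ there, and put
$$\theta=\theta_0+\frac{\xi_1}{\mathcal N},\qquad\zeta=\mathfrak d(\theta)+\delta\mathcal B_0+\frac{\xi_2}{\mathcal N},\qquad\mu=\mu_0+\frac{\hat\mu}{\mathcal N^2}.$$
Taylor's formula gives $\mathcal N(\zeta-\zeta_0)=\hat\mu-\xi_1^2/2+\xi_2+o(1)$. Hence
$$\bar\xi_1=\Phi_\theta\,\xi_1+\Phi_\zeta\,(\hat\mu-\xi_1^2/2+\xi_2)+o(1),\qquad\bar\xi_2=\mathcal N\delta\,(\mathcal B-\mathcal B_0)=O(\delta).$$
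The derivatives of $\Phi$ are taken at the fixed point. They are bounded, and $\Phi_\zeta$ is bounded away from zero. After an affine change of variables and parameter, which is bounded together with its inverse, the family converges in $C^3$ on compact sets to
$$(\xi_1,\xi_2)\mapsto(\hat\mu-\xi_1^2+\xi_2,\ 0).\tag{4.16}$$

We now use the main theorem of Wang and Young [28]. Let $(F_{\hat\mu}(\xi_1,\xi_2),0)$ be a family that maps a rectangle into its interior. Suppose that for one parameter value $F_{\hat\mu}(\cdot,0)$ is a Misiurewicz map, that the family unfolds it transversally, and that $\partial_{\xi_2}F\ne0$ at its critical points. Then every family of embeddings which is sufficiently $C^3$-close to this one has an SRB measure, with a positive Lyapunov exponent, for a set of parameters of positive measure.

The family (4.16) is the singular limit of the Hénon family. It satisfies these hypotheses at the Misiurewicz parameters slightly below $2$ [27]. Our maps are embeddings, since they are return maps of a flow. This proves (d).

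(e) Here $\mathfrak d=1+\mu^{-1}\cos(\theta-\theta_\varepsilon)+o(1)$. Up to $o(1)$, the map $\Pi$ collapses the annulus onto this graph and acts on the graph by
$$\theta\mapsto\theta-K\log\big(\mu+\cos(\theta-\theta_\varepsilon)\big)+\mathrm{const}.$$
The derivative of this circle map has the sign of $\mu+\cos(\theta-\theta_\varepsilon)+K\sin(\theta-\theta_\varepsilon)$.

For $\mu>\sqrt{1+K^2}$ the circle map is a diffeomorphism, and the proof of Theorem 3.1 applies. For $\mu<\sqrt{1+K^2}$ it is not monotone. A continuous invariant graph would lie within $o(1)$ of $\zeta=\mathfrak d(\theta)$. On it, $\Pi$ would induce an injective circle map uniformly close to a non-monotone one, which is impossible. ∎

## 5 Applications

### 5.1 Periodically Forced Planar Systems

Suppose that $f$ does not depend on $\theta$. This class contains the forced Liénard equations of [17], taken at a canard point, and the forced FitzHugh–Nagumo system of [26].

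**Proposition 5.1.** *Let Assumptions 1–2 hold, and suppose that $\langle e^{-i\theta}(f_xf_1+f_yg)\rangle$ does not vanish identically along the critical curve at $a=\varepsilon=0$. Then Assumption 3 holds for every sufficiently small fixed $\omega>0$, with*
$$\kappa=\frac{\omega^2}{2\dot\lambda(0)}+O(\omega^4).$$

*Proof.* The functions $X,Y,\lambda,G,T$ do not depend on $\omega$. Near $\tau=0$ we have $\operatorname{Re}\dot\lambda>0$. Let $\gamma$ be the preimage of $i[0,\omega]$ under $\lambda$, and let $L_\pm=L$ be a small constant. Then (A1) and (A2) hold. Also $H=\nu/\dot\lambda(0)+O(\nu^3)$, which gives $\kappa$. On the lateral sides $R=I(\pm L)+O(\omega)>\kappa$, which is (A3). The zeros of the analytic function in (R1) are isolated, so $u_*\neq0$ is not one of them when $\omega$ is small. ∎

For slow forcing the threshold is thus at $\lambda_+=\omega+O(\omega^2)$, where the rate of repulsion reaches the forcing frequency.

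### 5.2 The Forced van der Pol Equation

After moving the fold to the origin, the equation studied in [6] reads
$$x'=-y+x^2-\tfrac13x^3,\qquad\theta'=\omega,\qquad y'=\varepsilon(x+a+b\cos\theta).\tag{5.1}$$
Its canards without head leave the repelling branch at a point $x=u\in(0,2)$, at the height $s=u^2-u^3/3$.

**Theorem 5.2.** *Fix $\omega>0$, $b\neq0$ and $u\in(0,2)$. Let $\kappa(\omega)$ be given by (1.1), and put*
$$I_+=2u^2-\tfrac43u^3+\tfrac14u^4 .$$

*(a) If $I_+<\kappa(\omega)$, then $\mathcal T_s$ is a limit of attracting normally hyperbolic invariant tori of (5.1).*

*(b) If $I_+>\kappa(\omega)$, then there are no canard tori near this height, and there are horseshoes and strange attractors, in the sense of Theorem 3.2(b)–(d).*

*(c) Let $\omega_c\approx1.68$ solve $\kappa(\omega_c)=4/3$. Case (b) occurs for some $u$ if and only if $\omega<\omega_c$. For these frequencies, Theorem 3.2(a) and (e) hold as well.*

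*Proof.* On $J=(-\infty,2)$ we have
$$X=G=u,\qquad Y=u^2-u^3/3,\qquad\lambda=2u-u^2,\qquad T=2u-u^2/2 .$$
Assumptions 1–2 hold, and $I=\int u(2-u)^2\,du$ gives the formula for $I_+$, which tends to $4/3$ as $u\to2$. Since $dI_\pm/ds=2-u_\pm$, we have $I_->I_+$. By Lemma 2.2(b), $\Psi_s'\equiv1$. So all heights $0<s<4/3$ are regular.

The map $T$ sends $U=\{\operatorname{Re}u<2\}$ conformally onto $\mathbb C\setminus[2,\infty)$, which gives (A1). On the line $\operatorname{Im}\tau=H>0$ we can write $2-u=p-iH/p$, where $p>0$ decreases as $\operatorname{Re}\tau$ increases. Then
$$\operatorname{Re}\lambda=2p-p^2+H^2/p^2 .$$
This is positive for $p\le2$ and strictly decreasing for $p\ge2$. It therefore changes sign exactly once on each such line, namely on the curve
$$\gamma=1+\tfrac i2\nu-\sqrt{1-i\nu},\qquad\lambda(\gamma)=i\nu .$$
The only zero $u=1$ of $\lambda_u$ is not on this curve, so (A2) holds. Integrating $\operatorname{Im}\gamma=\nu/2+\operatorname{Im}\sqrt{1+i\nu}$ over $[0,\omega]$ gives (1.1).

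On each horizontal line, $R$ increases away from $\gamma$. For $H>0$ it tends to $+\infty$ in both directions. For $H=0$ it tends to $+\infty$ on the left, and to $4/3$ as $\tau\to2$. So if the level is below $4/3$, the lengths allowed by (A3) form non-empty intervals for each $H$, and the condition is open in $H$. A partition of unity gives smooth functions $L_\pm$.

If $\omega<\omega_c$, we obtain a resonant region. It is of type (R1), since $\langle e^{-i\theta}f_yg\rangle=-b/2$. If $\omega\ge\omega_c$, we stop $\gamma$ earlier and obtain non-resonant regions of every level below $4/3$. The theorem now follows from Theorems 3.1 and 3.2. ∎

The threshold does not depend on $b$. For $\omega<\omega_c$, an arbitrarily weak fixed forcing therefore destroys all the larger canard tori of the unforced system once $\varepsilon$ is small enough. The exponent $\omega^2/2$ found in [6] is the leading term of $\kappa(\omega)$. As $\omega\to0$, the critical amplitude is $u\sim\omega/2$ and $K\to2$, so the breakdown value of $\mu$ tends to $\sqrt5$.

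## 6 Summary and Outlook

A canard point on a folded limit cycle manifold of an analytic system produces an explosion of invariant tori, even when the rotation is fast and there is no symmetry. When the resonance $\lambda=i\omega$ is accessible in complex slow time, the explosion stops at $I_+=\kappa$. Larger canards are confined to exponentially narrow ranges of phase, and they form horseshoes and strange attractors. For the forced van der Pol equation this decides the fate of all canards without head, apart from the threshold size itself, at all frequencies.

Several questions remain.

- We treated tori of size bounded below as $\varepsilon\to0$. Their connection to the torus bifurcation, and canards with head, need further analysis.
- We found the exponent of $\Delta_\varepsilon$, but not its prefactor.
- We verified Assumption 3 only for systems of type (R1). Theorem 3.2 also covers type (R2), but applying it to a given neuron model requires the complex continuation of that model's limit cycles.
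- The frequency was held fixed. Estimates that are uniform as $\omega\to0$ would connect these results to the three time-scale regime of [17] and to the folded singularities of [6].
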